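\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newcommand\C{\mathbb C}
\renewcommand\H{\mathbb H}
\newcommand\Q{\mathbb Q}
\newcommand\R{\mathbb R}
\newcommand\Z{\mathbb Z}
\newcommand\del{\partial}
\newcommand\Hom{\operatorname{Hom}}
\newcommand\Ext{\operatorname{Ext}}
\newcommand\Bun{\operatorname{Bun}}
\newcommand\sign{\operatorname{sign}}
\newcommand\lk{\operatorname{lk}}
\newcommand\ch{\operatorname{ch}}
\newcommand\Sq{\operatorname{Sq}}
\newcommand\conn{\mathbin{\sharp}}
\newcommand\bconn{\mathbin{\natural}}

\numberwithin{equation}{section}
\swapnumbers
\theoremstyle{plain}
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}[Lemma]{Proposition}
\newtheorem{Corollary}[Lemma]{Corollary}
\newtheorem{Theorem}[Lemma]{Theorem}
\theoremstyle{definition}
\newtheorem{Definition}[Lemma]{Definition}
\theoremstyle{remark}
\newtheorem{Remark}[Lemma]{Remark}

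\begin{document}

\title[Simply connected spin $7$-manifolds]{The $t$-invariant classifies simply connected spin $7$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{57R55, 57R65, 57R90, 58J28}
\keywords{$\eta$-invariant, quaternionic line bundle, $7$-manifold, spin bordism, rational homology sphere}

\begin{abstract}
Crowley and Goette showed that their $t$-invariant determines a $2$-connected rational homology $7$-sphere up to almost diffeomorphism. We extend this to all closed simply connected spin $7$-manifolds, allowing arbitrary torsion in the second homology, by evaluating~$t$ on bundles over the third Postnikov stage. We also determine which invariants occur, and we show that~$t$ computes the whole piecewise linear structure set.

As applications we confirm a classification by Massey products proposed by Crowley and Goette, and we give an algebraic classification of the simply connected spin rational homology $7$-spheres with cyclic second homology. There are exactly $28\gcd(n,24)$ of them with $H_2\cong\Z/n$ and $H_3=0$.
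\end{abstract}

\maketitle

\section*{Introduction}

In~\cite{CG}, Crowley and Goette assigned a number $t_M(E)\in\Q/\Z$ to each quaternionic line bundle~$E$ over a closed spin $7$-manifold~$M$ with $H^3(M;\Q)=H^4(M;\Q)=0$. It can be computed from $\eta$-invariants and it extends the invariants $s_2$ and~$s_3$ of Kreck and Stolz~\cite{KS}. Their main result \cite[Theorem 0.1, Corollary 0.2]{CG} is about $2$-connected rational homology spheres. For these, $t_M$ refines the quadratic linking function~$q_M$ of~\cite{Cr}, so that $t_M$ and the Eells-Kuiper invariant~$\mu(M)$ determine the diffeomorphism type.

Since then, Crowley and Nordstr\"om~\cite{CN} have classified all $2$-connected $7$-manifolds. Kreck~\cite{Kr2} has classified simply connected $7$-manifolds with torsion-free~$H_2$, spin or not, in terms of characteristic numbers of bordisms. When $H_2$ has torsion, the only classification results we know are those of Xu~\cite{Xu}, where $H_3=0$ and $H_2$ has prime order. The classification of simply connected rational homology $7$-spheres is posed there as an open problem.

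In this paper we prove that the $t$-invariant classifies \emph{all} closed simply connected spin $7$-manifolds. Two adjustments to its definition are needed. First, we work with the set $\Bun_\Q(M)$ of quaternionic line bundles equipped with a rational trivialisation of~$c_2$. Then $t_M$ is defined for every~$M$, and nothing changes for the manifolds of~\cite{CG}. Second, we replace the group $H^4(M)$ by the third Postnikov stage of~$M$. A \emph{polarisation} is a $4$-connected map $f\colon M\to P$ to a CW complex with $\pi_i(P)=0$ for $i\ge4$. It always exists, and the homotopy type of~$P$ is determined by the quadratic map $\eta^*\colon\pi_2(M)\to\pi_3(M)$, see~\cite{Wh}. We obtain a function
\[ t_{M,f}\colon\Bun^+(P)\longrightarrow\Q/\Z\;,\qquad (E,u)\longmapsto t_M(f^*E)+u(f_*[M])\;. \]
Here $E$ is a bundle over the $7$-skeleton of~$P$, and $u$ is a $\Q/\Z$-cochain which cancels the obstruction to extending~$E$ over the $8$-cells (Definition~\ref{D:corr}). Our main result combines Theorems~\ref{T:class} and~\ref{T:real}.

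\begin{Theorem}\label{I:main}
Let $P$ be a simply connected CW complex with $\pi_2(P)$ and $\pi_3(P)$ finitely generated and $\pi_i(P)=0$ for $i\ge4$.
\begin{enumerate}
\item Let $f\colon M\to P$ and $g\colon N\to P$ be polarised closed spin $7$-manifolds. There are a homotopy sphere~$\Sigma$ and a diffeomorphism $h\colon N\conn\Sigma\to M$ with $f\circ h\simeq g$ if and only if $t_{M,f}=t_{N,g}$.
\item The function $t_{M,f}$ and the class $[M,f]\in\Omega_7^{\rm Spin}(P)$ determine each other. A bordism class with image $\sigma\in H_7(P)$ contains a polarised manifold if and only if
\[ \frown\sigma\colon H^3(P;\Z/m)\longrightarrow H_4(P;\Z/m) \]
is onto for all $m\ge1$.
\end{enumerate}
\end{Theorem}

\begin{Corollary}\label{I:cor}
Let $M$ and $N$ be closed simply connected spin $7$-manifolds whose first Pontrjagin classes are torsion, for instance rational homology spheres. They are diffeomorphic if and only if $\mu(M)=\mu(N)$ and they have polarisations in a common space with $t_{M,f}=t_{N,g}$.
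\end{Corollary}

\noindent
For arbitrary Pontrjagin class, the smooth classification is completed by a relative Eells-Kuiper invariant, see Theorem~\ref{T:class}\,(3).

The surgery step in part~(1) of Theorem~\ref{I:main} is a version of Kreck's modified surgery~\cite{Kr1}. What makes the $t$-invariant complete is Theorem~\ref{T:univ}: \emph{every} $\Q/\Z$-valued spin bordism invariant in dimension~$7$ is the $t$-invariant of a single quaternionic line bundle plus a cochain term.

The same fact lets us compare homotopy equivalent manifolds. By \cite[Theorem 0.3]{CG}, the $t$-invariant decides whether a homeomorphism of $2$-connected rational homology spheres is homotopic to a piecewise linear (PL) one. The next statement, taken from Theorems~\ref{T:bun} and~\ref{T:struct}, extends both this and the description of bundles in \cite[Theorem 0.1]{CG}. We write $M^\bullet$ for the complement of an open disc in~$M$.

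\begin{Theorem}\label{I:struct}
Let $M$ be a closed simply connected spin $7$-manifold.
\begin{enumerate}
\item Restriction $\Bun_\Q(M)\to\Bun_\Q(M^\bullet)$ is onto. Each fibre has twelve elements, and $t_M$ distinguishes them.
\item The PL structure set $\mathcal S(M)$ is a finitely generated abelian group in such a way that
\[ (h\colon N\to M,\;E)\longmapsto t_N(h^*E)-t_M(E) \]
identifies $\Bun_\Q(M^\bullet)$ with $\Hom(\mathcal S(M),\Q/\Z)$.
\end{enumerate}
In particular, a homotopy equivalence $h\colon N\to M$ is homotopic to a PL homeomorphism if and only if $t_N\circ h^*=t_M$.
\end{Theorem}

We then turn to cases in which the Postnikov stage can be eliminated. At the end of \cite[\S2.3]{CG}, Crowley and Goette propose a classification of manifolds with $H^3=0$ which would extend that of Hepworth~\cite{Hep}. Theorem~\ref{T:free} confirms it in the following form, where $L_x$ is the complex line bundle with first Chern class~$x$.

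\begin{Theorem}\label{I:free}
Closed simply connected spin $7$-manifolds $M$ with $H^3(M)=0$ are classified up to diffeomorphism by the cup product $H^2(M)\otimes H^2(M)\to H^4(M)$, the rational triple Massey products on~$H^2(M)$, the functions $q_M$ and $x\mapsto t_M(L_x\oplus L_x^*)$, and~$\mu(M)$.
\end{Theorem}

For cyclic~$H_2$ the classification is algebraic. In the following summary of Theorem~\ref{T:cyc} and Corollary~\ref{C:count}, a marking consists of a generator of $H^2(M;\Z/n)$ and an integral lift~$z$ of its Pontrjagin square.

\begin{Theorem}\label{I:cyc}
Marked simply connected spin rational homology $7$-spheres $M$ with $H_2(M)\cong\Z/n$ are classified by $(H^4(M),q_M,z)$, by $\mu(M)$ and by one further invariant~$s$. Every triple $(H,q,z)$ with $H$ finite and $q$ nonsingular occurs, with exactly $\gcd(n,24)$ values of~$s$. Forgetting markings, there are exactly $28\gcd(n,24)$ oriented diffeomorphism types with $H_3(M)=0$.
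\end{Theorem}

\noindent
For primes $n\ge5$ the last count agrees with \cite[Theorem 1.2]{Xu}. For $n=3$ we find $84$ manifolds where that theorem states~$28$; Remark~\ref{R:Xu} gives a short direct description of the additional invariant. We do not treat non-spin manifolds.

The paper has three sections. Section~\ref{S1} extends the $t$-invariant and proves its universal property. Section~\ref{S2} contains the general classification and realisation theorems and the computation of the structure set. Section~\ref{S3} derives the explicit classifications.

\section{Secondary invariants and spin bordism}\label{S1}

In this section we study the $t$-invariant as a bordism invariant. It is defined in Section~\ref{S11}, shown to be universal in Section~\ref{S12}, and applied to bundles over a fixed manifold in Section~\ref{S13}.

Manifolds are smooth, compact and spin unless they only serve as homology cycles. Diffeomorphisms and homotopy equivalences between them preserve orientations. An \emph{almost diffeomorphism} $N\to M$ is a diffeomorphism $N\conn\Sigma\to M$ for a homotopy sphere~$\Sigma$. We write $\Omega_*$ for spin bordism, so that
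\[ \Omega_0,\dots,\Omega_7=\Z,\ \Z/2,\ \Z/2,\ 0,\ \Z,\ 0,\ 0,\ 0\;. \]
The spin characteristic class $p=\frac{p_1}2$ takes the value $-24$ on the generator $K3$ of~$\Omega_4$. In the Atiyah-Hirzebruch spectral sequence $E^2_{i,j}=H_i(X;\Omega_j)$, the differentials~$d_2$ leaving the rows $j=0,1$ are dual to~$\Sq^2$, after reduction mod~$2$ if $j=0$, see~\cite{Te}.

\subsection{Rationally trivialised line bundles}\label{S11}

Let $W$ be an $8$-manifold and let $v,v'\in H^4(W;\Q)$ vanish on~$\del W$. We put $v\cdot v':=(\bar v\,v')[W,\del W]$ for any relative lift $\bar v$ of~$v$. These numbers are additive under gluing and invariant under bordism relative to the boundary. If $Z$ is a closed $8$-manifold and $v\in H^4(Z)$, then
\begin{equation}\label{E:int}
 v\cdot v+p\cdot v\in2\Z\;,\qquad\text{and}\qquad v\cdot v+p\cdot v\in24\Z\quad\text{if }v=c_2(E)
\end{equation}
for a quaternionic line bundle~$E$. The first statement is Wu's formula, and the second follows from the index theorem, see \cite[\S1.2]{CG}. Also $p\cdot p-\sign Z\in224\Z$. So if $M=\del W$ and $p_M$ is torsion, one has the Eells-Kuiper invariant
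\[ \mu(M)=\tfrac1{224}\,(p_W\cdot p_W-\sign W)\in\Q/\Z\;. \]
It is additive under connected sum and distinguishes the $28$ homotopy spheres~\cite{EK}.

Let $\Bun(X)=[X,BS^3]$, let $F$ be the homotopy fibre of $c_2\colon BS^3\to K(\Q,4)$, and put
\[ \Bun_\Q(X):=[X,F]\;. \]
If $H^3(X;\Q)=H^4(X;\Q)=0$, then $\Bun_\Q(X)=\Bun(X)$. Now let $M$ be any closed $7$-manifold and let $E\in\Bun_\Q(M)$. Since $\Omega_7(BS^3)=0$, there is a map of pairs $(W,M)\to(BS^3,F)$ extending~$E$, with $\del W=M$. It provides a lift $\bar c_2\in H^4(W,M;\Q)$ of the second Chern class.

\begin{Definition}\label{D:t}
The \emph{$t$-invariant} of $E\in\Bun_\Q(M)$ is
\[ t_M(E):=\tfrac1{24}\bigl(\bar c_2\,(c_2+p_W)\bigr)[W,M]\in\Q/\Z\;. \]
\end{Definition}

By~\eqref{E:int} this does not depend on~$W$, and for the manifolds of~\cite{CG} it is the invariant defined there. If the map to~$F$ extends over~$W$, then $\bar c_2=0$. Thus we have a homomorphism $t\colon\Omega_7(F)\to\Q/\Z$.

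\begin{Remark}
Given a connection on~$E$, the trivialisation selects a $3$-form $\hat c_2$ modulo exact forms with $d\hat c_2=c_2(E,\nabla^E)$. With this form, the application of the Atiyah-Patodi-Singer theorem~\cite{APS} in \cite[\S1.2]{CG} goes through unchanged. In the notation used there it gives the intrinsic formula
\[ t_M(E)=\frac12\Bigl(\frac{\eta+h}2(D_M^E)-(\eta+h)(D_M)+\int_M\widehat A\;\hat c_2\,\ch'\Bigr)\;. \]
Our proofs use only Definition~\ref{D:t}.
\end{Remark}

\subsection{The universal property of the \texorpdfstring{$t$}{t}-invariant}\label{S12}

The functor $\Hom(\Omega_*(-),\Q/\Z)$ is a cohomology theory, the Brown-Comenetz dual of spin bordism~\cite{BC}. Hence there is a space~$U$ with
\[ [X,U]=\Hom(\Omega_7(X),\Q/\Z)\qquad\text{and}\qquad\pi_i(U)=\Hom(\Omega_{7-i},\Q/\Z)\;. \]
The $t$-invariant is a map $\tau\colon F\to U$. The idea of organising $\eta$-invariants by $\Q/\Z$-duality is used by Bunke~\cite{Bu}, who also discusses the $t$-invariant. A cochain model for the analogue of~$U$ in dimension~$4$ is given in~\cite{BM}.

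\begin{Proposition}\label{P:tau}
The map $\tau$ induces isomorphisms on $\pi_i$ for $i\le6$ and an injection on~$\pi_7$.
\end{Proposition}

\begin{proof}
Both spaces are $2$-connected, with $\pi_3=\Q/\Z$, $\pi_4=0$ and $\pi_5=\pi_6=\Z/2$. An element of $\pi_3(F)$ is the trivial bundle over~$S^3$ with a trivialisation given by some $r\in H^3(S^3;\Q)=\Q$. Using the coboundary $D^4\times K3$, we find that its pullback to $S^3\times K3$ has $t$-invariant $\pm\frac1{24}\,r\,p[K3]=\mp r$. So $\tau$ is an isomorphism on~$\pi_3$.

On $\pi_7$ the map $\tau$ is $t_{S^7}\colon\Bun(S^7)=\Z/12\to\Q/\Z$, which is injective by \cite[Theorem 2.4]{CG}. Let $\gamma$ generate $\pi_5(F)\cong\pi_4(S^3)$. Because $\eta^3\ne0$ in $\pi_6(S^3)$, see~\cite{To}, we have $\gamma\circ\eta^2\neq0$. Therefore $\tau_*(\gamma)\circ\eta^2\ne0$, and so neither $\tau_*(\gamma)$ nor $\tau_*(\gamma\circ\eta)$ vanishes.
\end{proof}

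Let $X$ be a CW complex with skeleta~$X^k$. A bundle $E\in\Bun_\Q(X^7)$ and a class $u\in H^7(X^7;\Q/\Z)$ define a homomorphism
\[ \chi_{E,u}\colon\Omega_7(X^7)\longrightarrow\Q/\Z\;,\qquad[M,f]\longmapsto t_M(f^*E)+u(f_*[M])\;. \]
The group $\Omega_7(X)$ is the quotient of $\Omega_7(X^7)$ by the classes of the attaching maps $S^7\to X^7$ of the $8$-cells.

\begin{Definition}\label{D:corr}
Let $\Bun^+(X)$ be the set of pairs $(E,u)$ such that $\chi_{E,u}$ vanishes on the attaching maps of all $8$-cells. For a closed $7$-manifold $M$ and a map $f\colon M\to X$ we define
\[ t_{M,f}\colon\Bun^+(X)\longrightarrow\Q/\Z\;,\qquad(E,u)\longmapsto\chi_{E,u}[M,f]\;. \]
\end{Definition}

\begin{Theorem}\label{T:univ}
Every homomorphism $\chi\colon\Omega_7(X)\to\Q/\Z$ equals $\chi_{E,u}$ for some $(E,u)\in\Bun^+(X)$. Consequently $[M,f]=[N,g]\in\Omega_7(X)$ if and only if $t_{M,f}=t_{N,g}$.
\end{Theorem}

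\begin{proof}
By Proposition~\ref{P:tau}, $\tau$ induces an equivalence $F[6]\simeq U[6]$ of sixth Postnikov stages. Regard $\chi$ as a map $X^7\to U$. As $F\to F[6]$ is $7$-connected, the composite $X^7\to U[6]\simeq F[6]$ lifts to some $E\colon X^7\to F$. As $U\to U[6]$ is $7$-connected, the maps $\chi$ and $\tau\circ E$ are homotopic on~$X^6$.

So $\chi-\chi_{E,0}$ vanishes on the image of $\Omega_7(X^6)$, which is the kernel of $\Omega_7(X^7)\to H_7(X^7)$. Since $\Q/\Z$ is injective, $\chi-\chi_{E,0}$ is given by some $u\in\Hom(H_7(X^7),\Q/\Z)=H^7(X^7;\Q/\Z)$. The pair $(E,u)$ lies in $\Bun^+(X)$ because $\chi$ is defined on~$\Omega_7(X)$. The last claim holds because homomorphisms to $\Q/\Z$ separate the elements of any abelian group.
\end{proof}

\subsection{Bundles over \texorpdfstring{$7$}{7}-manifolds}\label{S13}

Let $M$ be a closed connected $7$-manifold. The map $\Omega_*(M)\to\Omega_*(M,M^\bullet)\cong\Omega_{*-7}$ is split by taking products with~$M$. Hence
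\begin{equation}\label{E:split}
 \Omega_7(M)=\Omega_7(M^\bullet)\oplus\Z\,[M,{\rm id}]\;,
\end{equation}
where the second coordinate is the degree.

\begin{Theorem}\label{T:bun}
Let $M$ be a closed connected spin $7$-manifold.
\begin{enumerate}
\item The map $\tau$ induces a bijection $\Bun_\Q(M^\bullet)\cong\Hom(\Omega_7(M^\bullet),\Q/\Z)$.
\item Restriction $\Bun_\Q(M)\to\Bun_\Q(M^\bullet)$ is onto. On each fibre, $\Bun(S^7)=\Z/12$ acts simply transitively and $t_M$ is injective.
\item If $M$ is simply connected and $H^4(M)$ is finite, then $c_2\colon\Bun(M)\to H^4(M)$ is onto.
\end{enumerate}
\end{Theorem}

\begin{proof}
Part (1) follows from Proposition~\ref{P:tau}, since $M^\bullet$ is homotopy equivalent to a complex of dimension at most~$6$.

Given $E^\bullet\in\Bun_\Q(M^\bullet)$, extend the corresponding homomorphism to $\Omega_7(M)$ using~\eqref{E:split}, and write the extension as~$\chi_{E,u}$. The class $u$ vanishes on~$M^\bullet$, so $E$ restricts to $E^\bullet$ by~(1). The group $\pi_7(F)=\Bun(S^7)$ acts transitively on the extensions of~$E^\bullet$ by connected sum. Bordism invariance gives $t_M(E\conn E')=t_M(E)+t_{S^7}(E')$, and $t_{S^7}$ is injective. This proves~(2).

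In (3), $M^\bullet$ is homotopy equivalent to a complex of dimension at most~$5$. Since $BS^3\to K(\Z,4)$ is $5$-connected, every class in $H^4(M^\bullet)=H^4(M)$ is the second Chern class of a bundle over~$M^\bullet$. Now apply~(2).
\end{proof}

For $M$ as in (3), each $v\in H^4(M)$ therefore extends over some coboundary~$W$. By~\eqref{E:int}, the \emph{quadratic linking function}
\[ q_M(v):=\tfrac12\,(v\cdot v+p_W\cdot v)\in\Q/\Z \]
is well defined, and $q_M(c_2(E))=12\,t_M(E)$. It determines the linking form and the class~$p_M$ through
\[ \lk_M(v,v')=q_M(v+v')-q_M(v)-q_M(v')\;,\quad\lk_M(p_M,v)=q_M(v)-q_M(-v)\;. \]
If $N$ is another such manifold, $\del W=M\sqcup-N$ and $v,v'\in H^4(W)$, then modulo~$\Z$
\begin{equation}\label{E:q}
 \tfrac12(v\cdot v+p_W\cdot v)=q_M(v)-q_N(v)\;,\qquad v\cdot v'=\lk_M(v,v')-\lk_N(v,v')\;.
\end{equation}

\section{The \texorpdfstring{$t$}{t}-invariant of simply connected \texorpdfstring{$7$}{7}-manifolds}\label{S2}

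In this section we prove Theorems~\ref{I:main} and~\ref{I:struct}. Section~\ref{S21} shows that the invariants are complete, Section~\ref{S22} determines their range, and Section~\ref{S23} treats homotopy equivalences.

We use two standard facts, see~\cite{Wa1}. Oriented rank~$4$ bundles over~$S^4$ are classified by the Euler number and by~$p$, which can be any two integers of equal parity. Consequently, by the Whitney trick, classes $e_i\in\pi_4(W)$ in a simply connected $8$-manifold with $e_i\cdot e_j=0$ and $p(e_i)=0$ for all $i,j$ are represented by disjoint embeddings of $S^4\times D^4$.

\subsection{Classification results}\label{S21}

Throughout this subsection $X$ is a simply connected CW complex, and $f\colon M\to X$ and $g\colon N\to X$ are $4$-connected maps from closed $7$-manifolds. The next proposition is a variant of \cite[Theorem B]{Kr1} for normal $3$-smoothings. It differs in that the tangent bundle of the bordism need not be pulled back from~$X$.

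\begin{Proposition}\label{P:surg}
Let $W$ be a spin bordism over~$X$ with $\del W=M\sqcup-N$. Then there are a homotopy sphere~$\Sigma$ and a diffeomorphism $h\colon N\conn\Sigma\to M$ with $f\circ h\simeq g$. If $p_M=f^*z$ with $z\in H^4(X)$, then $p_N=g^*z$ and
\begin{equation}\label{E:mu}
 \mu(\Sigma)=\tfrac1{224}\bigl((p_W-z)\cdot(p_W-z)-\sign W\bigr)\;.
\end{equation}
\end{Proposition}

\begin{proof}
After surgeries on interior spheres of dimension at most~$3$, the map $W\to X$ induces isomorphisms on $\pi_i$ for $i\le3$. Then so do the inclusions of $M$ and~$N$. By duality, $H_*(W,M)$ and $H_*(W,N)$ are free and concentrated in degree~$4$, and the intersection pairing between them is unimodular.

Since $\pi_3(M)\to\pi_3(W)$ is injective, $\pi_4(W)\to\pi_4(W,M)=H_4(W,M)$ is onto. Since $\pi_4(M)\to\pi_4(X)$ is onto, even $S:=\ker(\pi_4(W)\to\pi_4(X))$ maps onto $H_4(W,M)$. In the same way $S$ maps onto $H_4(W,N)$. So the kernel of each of these two maps is the radical of the intersection form $\lambda$ on~$S$. Let $V\subset S$ be a complement of the radical. It maps isomorphically to both relative groups, and $(V,\lambda)$ is unimodular.

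Attach $4$-handles to~$D^8$ to obtain a manifold~$Z$ with $H_4(Z)=V$, intersection form $-\lambda$ and $p_Z=-p_W|_V$. Then $\Sigma:=-\del Z$ is a homotopy sphere. Form $W\bconn Z$ along~$N$ and map $Z$ to a point of~$X$. This is a bordism between $M$ and $N\conn\Sigma$, whose homology relative to either end is $V\oplus V$. The diagonal is a direct summand of half rank on which the intersection form and $p$ vanish, and its elements are null-homotopic in~$X$. Surgery on a basis of the diagonal gives an $h$-cobordism over~$X$, compare \cite[Lemma 7.1]{KM} and \cite[Theorem 3]{Kr1}. This provides~$h$.

Almost diffeomorphisms preserve~$p$, so $p_M=f^*z$ implies $p_N=g^*z$. The group $H_4(W)$ is the sum of~$V$ and the image of $H_4(M)$, and this image lies in the radical. Moreover $z$ vanishes on~$V$. Hence the right hand side of~\eqref{E:mu} can be computed from $(V,\lambda,p_W|_V)$, and it equals the value of $\mu(\Sigma)$ given by the coboundary~$-Z$.
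\end{proof}

Suppose that $[M,f]=[N,g]$ and $p_M=f^*z$. Let $I_z\subset\Q/\Z$ be the group of values of $\frac1{224}(z^2-2pz)$ on $\Omega_8(X)$. Gluing two bordisms shows that the right hand side of~\eqref{E:mu} defines an element
\[ \mu_z(M,N)\in(\Q/\Z)/I_z \]
which is independent of~$W$.

\begin{Theorem}\label{T:class}
Let $f\colon M\to X$ and $g\colon N\to X$ be as above.
\begin{enumerate}
\item There is an almost diffeomorphism $h\colon N\to M$ with $f\circ h\simeq g$ if and only if $t_{M,f}=t_{N,g}$.
\item If this holds and $p_M$ is torsion, then $h$ can be chosen to be a diffeomorphism if and only if $\mu(M)=\mu(N)$.
\item If it holds and $p_M=f^*z$, then $h$ can be chosen to be a diffeomorphism if and only if $\mu_z(M,N)=0$.
\end{enumerate}
\end{Theorem}

\begin{proof}
Homotopy spheres are spin boundaries, so the existence of $h$ implies $[M,f]=[N,g]$. The converse is Proposition~\ref{P:surg}, and so (1) follows from Theorem~\ref{T:univ}. Part~(2) follows from $\mu(M)=\mu(N)+\mu(\Sigma)$. For~(3), the mapping cylinder of a diffeomorphism shows that $\mu_z(M,N)=0$ is necessary. If $\mu_z(M,N)=0$, we can add a closed manifold to~$W$ so that \eqref{E:mu} vanishes in $\Q/\Z$. Then $\Sigma$ is the standard sphere.
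\end{proof}

Taking $X=P$ gives Theorem~\ref{I:main}\,(1) and Corollary~\ref{I:cor}. Part~(3) applies to every simply connected~$M$. Indeed, the Moore-Postnikov tower of $(f,p_M)\colon M\to P\times K(\Z,4)$ contains a $4$-connected map $M\to X$ with $\pi_4(X)=p_M(\pi_4(M))\subset\Z$ and $\pi_i(X)=0$ for $i>4$, and $p_M$ is pulled back from this~$X$.

\subsection{Realising the invariants}\label{S22}

Let $P$ be as in Theorem~\ref{I:main}. Its homology groups are finitely generated. We call $\alpha\in\Omega_7(P)$ \emph{nondegenerate} if its image $\sigma\in H_7(P)$ has the property that $\frown\sigma\colon H^3(P;\Z/m)\to H_4(P;\Z/m)$ is onto for all $m\ge1$.

\begin{Theorem}\label{T:real}
A class $\alpha\in\Omega_7(P)$ contains a polarised manifold if and only if it is nondegenerate. In that case every non-empty representative can be turned into a polarised manifold by surgeries on spheres of dimension at most~$3$.
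\end{Theorem}

\begin{proof}
For a polarisation, $\frown\sigma$ is the composite
\[ H^3(P;\Z/m)\cong H^3(M;\Z/m)\cong H_4(M;\Z/m)\longrightarrow H_4(P;\Z/m)\;, \]
which is onto. For the converse we adapt the odd-dimensional surgery of~\cite{KM}. By surgeries on spheres of dimension at most~$2$ we make the representative $f\colon M\to P$ $3$-connected. As $\pi_4(P)=0$, it remains to kill
\[ K:=\ker\bigl(\pi_3(M)\to\pi_3(P)\bigr)=\pi_4(P,M)=H_4(P,M)\;. \]
Elements of $K$ are represented by embedded $3$-spheres with trivial normal bundles. Surgery on them, with any framing, gives another $3$-connected representative of~$\alpha$.

By nondegeneracy, $H_4(M;\Z/m)\to H_4(P;\Z/m)$ is onto. So $K\otimes\Z/m=H_4(P,M;\Z/m)$ injects into $H_3(M)\otimes\Z/m\subset H_3(M;\Z/m)$ for all~$m$. Since the groups are finitely generated, it follows that
\begin{equation}\label{E:K}
 0\longrightarrow K\longrightarrow H_3(M)\longrightarrow H_3(P)\longrightarrow0
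\end{equation}
is split exact. This holds for every $3$-connected representative.

If $K$ is infinite, choose $e\in K$ generating an infinite cyclic summand of $H_3(M)$. Surgery on $e$ replaces $H_3(M)$ by $H_3(M)/\Z e$, see \cite[\S5]{KM}, and so it lowers the rank of~$K$. Thus we may assume that $K$ is finite.

Next we show that the linking form is nonsingular on~$K$. We write $T$ for torsion subgroups and define $D\colon TH^4(P)\to TH_3(M)$ by $Dv=f^*v\frown[M]$. If $v$ is the Bockstein of $u\in H^3(P;\Q/\Z)$ and $e\in K$, then $\lk(Dv,e)=\pm u(f_*e)=0$. Suppose that $f_*Dv=v\frown\sigma$ vanishes. Then $v$ vanishes on $u\frown\sigma$ for all $u\in H^3(P;\Z/m)$, hence on $H_4(P;\Z/m)$. So $v\equiv0$ mod~$m$ for all~$m$, and $v=0$. Thus $f_*D\colon TH^4(P)\to TH_3(P)$ is injective, and it is bijective because both groups have the same order. Therefore $TH_3(M)$ is the orthogonal direct sum of $K$ and the image of~$D$, which proves the claim.

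By \cite[Theorem 6]{Wa2}, every nonsingular symmetric form on a finite group is the discriminant form $L^*/L$ of an integral lattice~$L$. A basis of $L^*$ gives generators $e_1,\dots,e_k$ of~$K$ and a symmetric rational matrix $B$ with
\[ B_{ij}\equiv\lk(e_i,e_j)\mod\Z\qquad\text{and}\qquad|\det B|=1/|K|\;. \]
Represent the $e_i$ by disjoint framed spheres. We can change their rational linking numbers by arbitrary integers, using connected sums with meridians off the diagonal and changes of framing on the diagonal. So we can arrange that the linking matrix is exactly~$B$.

Let $M_0$ be the complement of the open tubes, with meridians $m_i$ and longitudes~$l_i$, and let $J=\ker(H_3(M_0)\to H_3(P))$. Because the $e_i$ are torsion classes, the $m_i$ freely generate the kernel of $H_3(M_0)\to H_3(M)$. This kernel has index $|K|$ in~$J$. Rationally $l_i=\sum_jB_{ij}m_j$, so the $l_i$ generate a subgroup of $J$ of index $|K|\,|\det B|=1$. The result $M'$ of the $k$ surgeries therefore has $H_3(M')=H_3(M_0)/J=H_3(P)$. By~\eqref{E:K}, applied to~$M'$, it is polarised.
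\end{proof}

Together with Theorem~\ref{T:univ}, this completes the proof of Theorem~\ref{I:main}.

\subsection{Detecting exotic homotopy equivalences}\label{S23}

Let $M$ be closed and simply connected. Let $\mathcal S(M)$ be the set of homotopy equivalences $h\colon N\to M$, where $h$ and $h'$ are identified if $h^{-1}\circ h'$ is homotopic to an almost diffeomorphism. Since $PL/O$ is $6$-connected, this is the PL structure set of~$M$.

\begin{Theorem}\label{T:struct}
The map $h\mapsto[N,h]-[M,{\rm id}]$ is a bijection $\mathcal S(M)\to\Omega_7(M^\bullet)$. For the resulting group structure, the pairing $t_N(h^*E)-t_M(E)$ identifies $\Bun_\Q(M^\bullet)$ with $\Hom(\mathcal S(M),\Q/\Z)$.
\end{Theorem}

\begin{proof}
The map is defined by~\eqref{E:split}, and it is injective by Proposition~\ref{P:surg} with $X=M$. For surjectivity, let $h_0\colon N_0\to M$ have degree one and let $f\colon M\to P$ be a polarisation. The class $[N_0,f\circ h_0]$ has image $f_*[M]\in H_7(P)$, so it is nondegenerate. By Theorem~\ref{T:real} we can reach a polarised manifold~$N$ by attaching handles of index at most~$4$ to $N_0\times[0,1]$. Since $f$ is $4$-connected, the map from this bordism to~$P$ lifts to~$M$ relative to~$N_0$.

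We obtain a degree one map $h\colon N\to M$ which is bordant to~$h_0$ and induces isomorphisms on $H_i$ for $i\le3$. By Poincar\'e duality for the homology kernels, $h$ is a homology equivalence and hence a homotopy equivalence. The second statement now follows from Theorem~\ref{T:bun}.
\end{proof}

\section{Manifolds with finite fourth cohomology}\label{S3}

In this section $M$ and $N$ are closed simply connected $7$-manifolds with finite~$H^4$. Section~\ref{S31} reformulates Proposition~\ref{P:surg} in terms of characteristic numbers. We apply this to torsion-free~$H_2$ in Section~\ref{S32} and to finite cyclic~$H_2$ in Section~\ref{S33}. Two bordism computations are postponed to Section~\ref{S34}.

\subsection{A criterion in terms of characteristic numbers}\label{S31}

Let $Y$ be a simply connected space with finitely generated homology groups. We assume that $\pi_3(Y)=0$, that $H_4(Y)$ is torsion-free and that $\pi_4(Y)\to H_4(Y)$ is injective. Then $H_3(Y)=0$. For $Y=K(\Z^r,2)$ the following result is essentially contained in \cite[Theorem 6]{Kr1} and \cite[Theorem 4]{Kr2}, and the device of multiplying by $K(\Z^m,4)$ is taken from~\cite{Kr2}. For $Y$ a point it is Crowley's classification~\cite{Cr}.

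\begin{Proposition}\label{P:crit}
Let $f\colon M\to Y$ and $g\colon N\to Y$ induce isomorphisms on~$\pi_2$. Let $A\colon H^4(M)\to H^4(N)$ be an isomorphism with $A\circ f^*=g^*$ and $q_N\circ A=q_M$. Suppose that there is a bordism $W$ over~$Y$ between $M$ and $N$ with
\[ z\cdot z'=p_W\cdot z=0\qquad\text{for all }z,z'\in H^4(Y)\;. \]
Then there is an almost diffeomorphism $h\colon N\to M$ with $f\circ h\simeq g$ and $h^*=A$.
\end{Proposition}

\begin{proof}
We first reduce to the case where $f^*$ is onto in degree~$4$. By surgery we make $W\to Y$ $4$-connected. Then $H^5(W,\del W)\cong H_3(W)=0$. So for generators $v_1,\dots,v_m$ of $H^4(M)$, the pairs $(v_i,Av_i)$ extend to classes $w_i\in H^4(W)$. By~\eqref{E:q}, $z\mapsto z\cdot w_i$ is an integer-valued homomorphism on $H^4(Y)$. It is given by a class in $H_4(Y)$, which lifts to $H_4(W)$. After subtracting the Poincar\'e dual of the lift from~$w_i$, we have $z\cdot w_i=0$ for all~$z$.

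Again by~\eqref{E:q}, the numbers $w_i\cdot w_j$ and $\frac12(w_i\cdot w_i+p\cdot w_i)$ are integers. We make them zero by adding copies of $\pm S^4\times S^4$ and $\pm\H P^2$, mapped to a point of~$Y$, on which the $w_i$ are zero or generators. We can now replace $Y$ by $Y\times K(\Z^m,4)$, and we again make $W\to Y$ $4$-connected.

So assume that $f^*$ is onto. Let $r_1,\dots,r_k$ be a basis of $R:=\ker f^*=\ker g^*\subset H^4(Y)$, and let $X$ be the homotopy fibre of $(r_i)\colon Y\to K(\Z^k,4)$. Choose lifts of $f$ and $g$ to~$X$. We claim that they are $4$-connected.

Since $R$ has finite index, our assumptions on $Y$ give $\pi_4(X)=0$. The group $H^3(M)=\Ext(H_2(M),\Z)$ is the image of $H^3(Y)$. Hence $H^4(Y,M)=R$, and $H^4(Y,X)\to H^4(Y,M)$ is an isomorphism. Moreover $H^5(Y,M)$ injects into the torsion-free group $H^5(Y)$, so $H_4(Y,M)$ is torsion-free. Therefore
\[ \pi_4(Y,M)=H_4(Y,M)\longrightarrow H_4(Y,X)=\pi_4(Y,X)=\Z^k \]
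is an isomorphism. Dividing by the image of $\pi_4(Y)$ gives $\pi_3(M)\cong\pi_3(X)$. The same argument applies to~$N$, which proves the claim.

The obstructions to extending the lifts over~$W$ are classes $\bar r_i\in H^4(W,\del W)$ which map to the~$r_i$. Let $e_i\in H_4(W)$ be their Poincar\'e duals. Then $e_i\cdot e_j=0$, $p(e_i)=0$ and $z(e_i)=0$ for all $z\in H^4(Y)$. As $H_4(Y)$ is torsion-free, $e_i$ comes from $H_5(Y,W)=\pi_5(Y,W)$. So the $e_i$ are represented by disjoint embeddings of $S^4\times D^4$ which are null-homotopic in~$Y$.

Let $W_0$ be the complement of their interiors. The $\bar r_i$ are the images of the Thom classes in $H^4(W,W_0)$, so they vanish in $H^4(W_0,\del W)$. Thus the lifts extend over~$W_0$. Surgery on the $e_i$ gives a bordism $W'$ over~$Y$, obtained from $W_0$ by attaching copies of $D^5\times S^3$. Since $H^4(W',W_0)=0$, the lifts extend over~$W'$. Proposition~\ref{P:surg} now provides~$h$, and $h^*=A$ because $f^*$ is onto.
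\end{proof}

As a first consequence, Theorem~\ref{I:main} simplifies when $H_2$ is finite of order prime to~$6$.

\begin{Corollary}
Let $f\colon M\to P$ and $g\colon N\to P$ be polarised rational homology spheres with $|H_2(P)|$ prime to~$6$. They are almost diffeomorphic over~$P$ if and only if $f_*[M]=g_*[N]\in H_7(P)$ and $q_M\circ f^*=q_N\circ g^*$ on~$H^4(P)$.
\end{Corollary}

\begin{proof}
The conditions are clearly necessary. Assuming them, we show that $\alpha=[M,f]-[N,g]$ vanishes in the finite group $\Omega_7(P)$. For $u\in H^3(P;\Q/\Z)$, the bordism invariant $(p_M\,f^*u)[M]$ is determined by $q_M\circ f^*$, so it vanishes on~$\alpha$. For a prime $\ell\ge5$, the spectral sequence shows that the $\ell$-primary part of~$\alpha$ is $c\times K3$ for some $\ell$-primary $c\in H_3(P)$. Then $24\,u(c)=0$ for all~$u$, and so $c=0$.

The space $P$ is the product of its primary parts, and those at $2$ and~$3$ form a factor $K(G,3)$. The images of $[M,f]$ and $[N,g]$ in $\Omega_7(K(G,3))$ are nondegenerate. By Theorem~\ref{T:real} they contain $2$-connected polarised manifolds. By~\eqref{E:q} these induce the same quadratic function on $H^4(K(G,3))=\Ext(G,\Z)$. Proposition~\ref{P:crit}, with $Y$ a point, gives an almost diffeomorphism between them which is compatible with the polarisations on~$H^4$. It is then compatible on~$H_3$, and hence up to homotopy. So the remaining part of~$\alpha$ vanishes as well.
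\end{proof}

\subsection{Torsion-free second homology}\label{S32}

The condition $H^3(M)=0$ means that $H_2(M)$ is torsion-free and $H^4(M)$ is finite. All rational triple Massey products of classes in $H^2(M)$ are then defined without indeterminacy, and we put
\[ m_M(x_1,x_2,x_3,x_4):=\bigl(\langle x_1,x_2,x_3\rangle\,x_4\bigr)[M]\in\Q\;. \]
We also put $s_M(x):=t_M(L_x\oplus L_x^*)$. Note that $c_2(L_x\oplus L_x^*)=-x^2$.

\begin{Theorem}\label{T:free}
Let $H^3(M)=H^3(N)=0$. Isomorphisms $A\colon H^i(M)\to H^i(N)$ for $i=2,4$ are induced by an almost diffeomorphism if and only if they preserve cup products and the functions $m$, $s$ and~$q$. They are induced by a diffeomorphism if and only if in addition $\mu(M)=\mu(N)$.
\end{Theorem}

By Theorem~\ref{T:bun}\,(3), the $\hat t$-invariant of \cite[\S2.3]{CG} determines both $s$ and~$q$. So this is the classification proposed there, with cup products counted as part of the Massey product structure. The proof needs the following lemma; computations of this kind go back to \cite{KS} and~\cite{Hep}.

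\begin{Lemma}\label{L:torus}
Let $Y=K(\Z^r,2)$. Then $\Omega_7(Y)=0$. Homomorphisms $\lambda\colon H^8(Y)\to\Z$ and $\rho\colon H^4(Y)\to\Q$ have the form $\lambda(w)=w[Z]$ and $\rho(z)=(pz)[Z]$ for a closed $8$-manifold $Z\to Y$ if and only if
\begin{equation}\label{E:24}
 \lambda(x^4)-\rho(x^2)\in24\Z\qquad\text{for all }x\in H^2(Y)\;.
\end{equation}
\end{Lemma}

\begin{proof}
The derivation $\Sq^2$ of $H^*(Y;\Z/2)$ has no homology in positive degrees, by the K\"unneth formula and the case $r=1$. Hence $E^3_{6,1}=0$, and there are no other terms of total degree~$7$.

Condition~\eqref{E:24} is necessary by~\eqref{E:int}. Conversely, taking its third difference in the directions $x,x',x''$ gives
\[ 12\,\lambda\bigl(xx'x''(x+x'+x'')\bigr)\in24\Z\;. \]
So $\lambda$ vanishes mod~$2$ on $\Sq^2H^6(Y;\Z/2)$. Thus $\lambda\in H_8(Y)$ lies in the kernel of~$d_2$, and the later differentials have trivial targets. After subtracting a closed manifold we may assume that $\lambda=0$. For a basis $(x_i)$ of $H^2(Y)$ we then have $\rho(x_i^2)\in24\Z$ and $\rho(x_ix_j)\in12\Z$.

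Let $Q$ be the disjoint union of three copies of $\C P^3$ and a cubic threefold with reversed orientation. Its hyperplane class $x$ satisfies $x^3[Q]=3-3=0$ and $(px)[Q]=6+6=12$. Let $x'$ generate $H^2(S^2)$. The remaining values of $\rho$ are generated by $S^2\times Q$, with either $x_i=x+x'$ or $(x_i,x_j)=(x,x')$, and with all other basis elements zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:free}]
Necessity is clear. Let $Y=K(H_2(M),2)$, let $f$ be the canonical map, and choose $g$ with $g^*=A\circ f^*$ on~$H^2$. The same equation then holds on~$H^4$. By Lemma~\ref{L:torus} there is a bordism $W$ over~$Y$ with $\del W=M\sqcup-N$.

Represent classes $x_1,\dots,x_4\in H^2(Y)$ by closed forms $\omega_i$ on~$W$, and choose forms $\gamma_{ij}$ on $\del W$ with $d\gamma_{ij}=\omega_i\omega_j$. Then
\[ (x_1x_2)\cdot(x_3x_4)=\int_W\omega_1\omega_2\omega_3\omega_4-\int_{\del W}\gamma_{12}\,\omega_3\omega_4\;. \]
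Exchanging $x_1$ and $x_3$ changes this number by $\int_{\del W}(\gamma_{12}\omega_3-\omega_1\gamma_{23})\omega_4$. Up to sign this is the difference of $m_M$ and~$m_N$, so it is zero. Hence $(x_1x_2)\cdot(x_3x_4)$ is symmetric in all four variables. It is an integer by~\eqref{E:q}, so it defines a homomorphism $\lambda\colon H^8(Y)\to\Z$.

Put $\rho(z)=p_W\cdot z$. Modulo~$\Z$, the number $\frac1{24}(\lambda(x^4)-\rho(x^2))$ equals $s_M(f^*x)-s_N(g^*x)=0$. By Lemma~\ref{L:torus} we can add a closed manifold to $W$ so that $\lambda$ and $\rho$ vanish. Now Proposition~\ref{P:crit} gives the almost diffeomorphism, and $\mu$ detects the homotopy sphere.
\end{proof}

\subsection{Cyclic second homology}\label{S33}

Fix $n\ge2$. Let $K_n=K(\Z/n,2)$, with fundamental class~$x$. Put $n'=n$ if $n$ is odd and $n'=2n$ if $n$ is even. Classes in $H^4(K_n;G)$ correspond to homogeneous quadratic functions $\Z/n\to G$. The Pontrjagin square $\wp(x)\in H^4(K_n;\Z/n')$ corresponds to $k\mapsto k^2$, and it gives an isomorphism $H_4(K_n)\cong\Z/n'$, see~\cite{Wh}. Let $Y_n$ be the homotopy pullback of
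\[ K_n\stackrel\wp\longrightarrow K(\Z/n',4)\longleftarrow K(\Z,4)\;, \]
and let $z\in H^4(Y_n)$ be the resulting integral lift of~$\wp(x)$.

The map $Y_n\to K_n$ is a principal $K(\Z,4)$-fibration, and $z$ restricts to $n'$ times the generator on the fibre. So $z$ maps the sequence $0\to\Z\to H_4(Y_n)\to H_4(K_n)\to0$ isomorphically to $0\to n'\Z\to\Z\to\Z/n'\to0$. Thus $Y_n$ satisfies the assumptions of Section~\ref{S31}, and $H^4(Y_n)=\Z z$.

A \emph{marking} of $M$ is a map $\varphi\colon M\to Y_n$ which induces an isomorphism on~$\pi_2$. Let $\Lambda_n\subset\Z^2$ be the group of pairs $(z\cdot z,\,p\cdot z)$ of closed $8$-manifolds over~$Y_n$. It is contained in $\Lambda:=\{(a,b)\in\Z^2\mid a\equiv b\bmod2\}$. The next two lemmas are proved in Section~\ref{S34}.

\begin{Lemma}\label{L:bord}
We have $\Omega_7(K_n)=0$. If $H_2(M)\cong\Z/n$, then $M$ has a marking, and every marking extends over a coboundary $W$ with $H_3(W)=0$.
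\end{Lemma}

\begin{Lemma}\label{L:lattice}
Let $d=\gcd(n,24)$. Then
\[ \Lambda_n=\begin{cases}\{(a,b)\in\Z^2\mid a\equiv b\bmod2d\}&\text{if }4\nmid n\;,\\
\{(a,b)\in\Z^2\mid a\equiv b\bmod d,\ a\text{ even}\}&\text{if }4\mid n\;.\end{cases} \]
In both cases $\Lambda_n$ has index $d$ in~$\Lambda$.
\end{Lemma}

Using any coboundary over~$Y_n$ we define
\[ s(M,\varphi):=[z\cdot z,\;p_W\cdot z]\in\Q^2/\Lambda_n\;. \]
We call $(H,q,z,s)$ \emph{admissible} if $H$ is a finite abelian group, $q\colon H\to\Q/\Z$ is a function such that $q(v+v')-q(v)-q(v')$ is a nonsingular bilinear form, $z\in H$, and $s=[a,b]\in\Q^2/\Lambda_n$ satisfies
\[ \tfrac12(a+b)\equiv q(z)\qquad\text{and}\qquad\tfrac12(a-b)\equiv q(-z)\mod\Z\;. \]
These congruences fix $(a,b)$ modulo~$\Lambda$. So for given $(H,q,z)$ there are $\gcd(n,24)$ choices of~$s$.

\begin{Theorem}\label{T:cyc}
The assignment
\[ (M,\varphi)\longmapsto\bigl(H^4(M),\,q_M,\,\varphi^*z,\,s(M,\varphi)\bigr) \]
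is a bijection from almost diffeomorphism classes of marked simply connected spin rational homology $7$-spheres with $H_2\cong\Z/n$ to isomorphism classes of admissible quadruples. Together with~$\mu$ it classifies these marked manifolds up to diffeomorphism.
\end{Theorem}

\begin{proof}
Let $M$ and $N$ have isomorphic quadruples. The disjoint union of coboundaries of $M$ and~$-N$ and a suitable closed manifold is a bordism over $Y_n$ with $z\cdot z=p\cdot z=0$. So Proposition~\ref{P:crit} gives injectivity, and the statement about $\mu$ follows as before.

Now let $(H,q,z,s)$ be admissible. There are a nondegenerate lattice $(L,\lambda)$ and a characteristic element $p\in L^*$ with $H\cong L^*/L$ and $q(v)=\frac12\lambda^{-1}(v,v+p)$. Indeed, $q$ is the sum of a homogeneous quadratic function and a linear function. The first comes from an even lattice by \cite[Theorem 6]{Wa2}, and the second is obtained by choosing $p\in2L^*$; compare~\cite{Cr}. Lift $z$ to $\tilde z\in L^*$. By adding orthogonal summands $(L,\lambda,p,\tilde z)=(\Z,\pm1,1,\pm1)$, we can change the pair $(\lambda^{-1}(\tilde z,\tilde z),\lambda^{-1}(p,\tilde z))$ by any element of~$\Lambda$. So we may assume that this pair represents~$s$.

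Let $T\subset\R^8$ be a regular neighbourhood of the Moore space $S^2\cup_ne^3$. The group $\pi_3(T)\cong\Z/n'$ is generated by the Hopf map~$\eta$, and $\pi_3(\del T)$ maps onto it. For each element $e_i$ of a basis of~$L$, attach a $4$-handle to $T$ along a sphere representing $\tilde z(e_i)\,\eta$. The result $W$ has $H_4(W)=L$ and $H_3(W)=0$. By changing the linking and the framings of the attaching spheres, we arrange that its intersection form is~$\lambda$ and that $p_W=p$.

The class $\wp(x)$ takes the value $\tilde z(e_i)$ mod~$n'$ on~$e_i$. So $x$ and $\tilde z$ define a map $W\to Y_n$. The pair $(W,\del W)$ is $3$-connected, so this map restricts to a marking of~$\del W$. Finally $H^4(\del W)=L^*/L$, and the quadruple of $\del W$ is the given one.
\end{proof}

\begin{Remark}\label{R:mark}
The dependence on the marking is also algebraic. Any two markings are related by two moves. The first replaces $(x,z)$ by $(kx,k^2z)$ for an integer $k$ prime to~$6n$, and so it replaces $[a,b]$ by $[k^4a,k^2b]$. The second changes the lift from $K_n$ to~$Y_n$ by a class $w\in H^4(M)$. It replaces $z$ by $z+n'w$. If we extend $w$ over the coboundary of Lemma~\ref{L:bord}, we see that it adds
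\[ \bigl(2n'\,z\cdot w+n'^2\,w\cdot w,\;n'\,p\cdot w\bigr) \]
to~$s$. The function $q$ determines $z\cdot w$ modulo~$\Z$ and $(w\cdot w,p\cdot w)$ modulo~$\Lambda$, and therefore it determines this pair modulo~$\Lambda_n$. So unmarked manifolds correspond to admissible quadruples modulo the two moves.
\end{Remark}

\begin{Corollary}\label{C:count}
The closed simply connected spin $7$-manifolds with $H_2\cong\Z/n$ and $H_3=0$ form exactly $\gcd(n,24)$ almost diffeomorphism classes and $28\gcd(n,24)$ oriented diffeomorphism classes.
\end{Corollary}

\begin{proof}
Here $H^4=0$ and $s\in\Lambda/\Lambda_n$. The second move of Remark~\ref{R:mark} is trivial. The first move fixes~$s$, because $k^2\equiv1$ mod~$24$ and $24\Z^2\subset\Lambda_n$. Finally, $\mu$ shows that the group of homotopy spheres acts freely.
\end{proof}

Putting $n=0$ in this formula gives the known number $672$ of simply connected spin manifolds with the cohomology ring of $S^2\times S^5$, see~\cite{Re}.

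\begin{Remark}\label{R:Xu}
Since the case $n=3$ disagrees with \cite[Theorem 1.2]{Xu}, we describe the invariant directly. Let $H_2(M)\cong\Z/3$ and $H_3(M)=0$, and extend a generator $x\in H^2(M;\Z/3)$ over a spin coboundary~$W$. Both $x^2$ and $p$ are reductions of classes in $H^4(M)=0$, so the number
\[ \bigl(x^2(x^2-p_W)\bigr)[W,M]\in\Z/3 \]
is defined. It does not depend on the sign of~$x$. It vanishes for closed~$W$, because Wu's formula gives $2x^4=\mathcal P^1(x^2)=p_1x^2=2px^2$. Hence it is an almost diffeomorphism invariant of~$M$. It takes the value~$0$ on~$\del T$. It takes the value~$2$ on the boundary of the manifold built from $T$ and one $4$-handle with $(L,\lambda,p,\tilde z)=(\Z,1,1,-1)$.
\end{Remark}

\subsection{Bordism computations}\label{S34}

Let $y\in H^3(K_n)$ be the integral Bockstein of~$x$. We use the letters $x$ and $y$ also for their reductions, and we recall the following facts from~\cite{Ca}. We have $H_3(K_n)=0$ and $H_7(K_n)\cong\Z/\gcd(n,6)$. If $3\mid n$, then $\mathcal P^1y$ has non-zero mod~$3$ Bockstein. If $n$ is even, then in degrees at most~$8$ the ring $H^*(K_n;\Z/2)$ is polynomial on $x$, $y$ and~$\Sq^2y$. We will use repeatedly that a mod~$\ell$ class with non-zero mod~$\ell$ Bockstein is non-zero on some integral homology class of order~$\ell$. For even~$n$ the Cartan formula gives
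\begin{equation}\label{E:sq}
 \Sq^2(xy)=x^2y+x\Sq^2y\;,\qquad\Sq^1\Sq^2(xy)=xy^2+\Sq^1x\,\Sq^2y\ne0\;.
\end{equation}

\begin{proof}[Proof of Lemma~\ref{L:bord}]
We compare $K_n$ with $K(\Z,3)$ by means of~$y$. Let $\iota$ be the fundamental class of $K(\Z,3)$. The non-zero terms of total degree~$7$ in its spectral sequence are $E^2_{3,4}=\Z$ and
\[ E^2_{5,2}=\Z/2\;,\qquad E^2_{6,1}=\Z/2\;,\qquad E^2_{7,0}=\Z/3\;, \]
the last three being detected by $\Sq^2\iota$, $\iota^2$ and~$\mathcal P^1\iota$. The characteristic number $p\,\iota$ is $\pm24$ on $S^3\times K3$. It is $\pm2$ on the $3$-sphere bundle over $S^4$ with Euler number~$0$ and $p=2$. So $E^\infty_{3,4}$ has index at least~$12$ in $\Omega_7(K(\Z,3))$. It follows that all four terms survive and that $\Omega_7(K(\Z,3))\cong\Z$.

Now let $\alpha\in\Omega_7(K_n)$ have filtration~$k$, with leading term $c\in E^2_{k,7-k}$. Since $\alpha$ has finite order, it maps to zero in $\Omega_7(K(\Z,3))$. Hence $y_*c=0$. We show that the filtration of $\alpha$ can be lowered.

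If $k=7$, then $\mathcal P^1y$ vanishes on~$c$, so the $3$-primary part of $c$ is zero. Since $d_2c=0$, the class $\Sq^2(xy)$ vanishes on~$c$, and by~\eqref{E:sq} the $2$-primary part is zero too. For $k=5,6$ we may assume that $n$ is even. If $k=6$, then $y^2$ vanishes on~$c$, so $c$ is a multiple of $[\C P^3]=d_2[\C P^4]$. If $k=5$, then $\Sq^2y$ vanishes on~$c$. By~\eqref{E:sq}, $c$ is then annihilated by the kernel of $\Sq^2$ on $H^5(K_n;\Z/2)$, so it is in the image of~$d_2$. There are no non-zero terms with $k\le4$. Hence $\alpha=0$.

Given $M$ and a generator $x\in H^2(M;\Z/n)$, we can thus choose a coboundary with a $4$-connected map $W\to K_n$. Then $H_3(W)=0$ and $H_2(M)\cong H_2(W)$, so $H^5(W)\cong H_3(W,M)=0$. Therefore the map lifts to~$Y_n$, which gives a marking of~$M$. Any other marking with the same $x$ differs from it by a class in $H^4(M)$. This class extends over~$W$ because $H^5(W,M)\cong H_3(W)=0$.
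\end{proof}

\begin{proof}[Proof of Lemma~\ref{L:lattice}]
Let $Z\to Y_n$ be closed and put $(a,b)=(z\cdot z,p\cdot z)$. We first prove the congruences. By~\eqref{E:int} we have $a\equiv b$ mod~$2$. If $3\mid n$, then $z\equiv x^2$ mod~$3$. So $2z^2=\mathcal P^1z=2pz$, and $a\equiv b$ mod~$3$. If $4\mid n$, then $\Sq^1x=0$. So $z^2\equiv x^4=\Sq^2(x^3)=0$ mod~$2$, and $a$ is even.

Next we show that $a\equiv b$ mod~$4$ for even~$n$. By reducing $x$ mod~$2$ we may assume that $n=2$. The classes $w_2$ and $p_1$ identify the fourth Postnikov stage of $BSO(3)$ with~$Y_2$. Hence $Y_2$ maps to $BSO[4]=BSO[7]$, and over~$Z$ this map lifts to~$BSO$. We obtain a real vector bundle $\xi$ over $Z$ with $p_1(\xi)=z$ and $w_4(\xi)=0$. The Dirac operator twisted by the reduced class of $\xi\otimes\C$ has index
\[ \tfrac1{12}\bigl(z^2-2p_2(\xi)-pz\bigr)[Z]\in\Z\;. \]
Since $p_2(\xi)\equiv w_4(\xi)^2=0$ mod~$2$, the congruence follows.

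Now let $8\mid n$. We must show that $a\equiv b$ mod~$8$. Reduce $x$ mod~$4$ to get a class $[Z]\in\Omega_8(K_4)$. Then $a-b$ mod~$8$ is the value on $[Z]$ of the characteristic number $\theta=\wp^2-p\,\wp$. By~\eqref{E:24}, $\theta$ vanishes on the image of $\Omega_8(\C P^\infty)$.

As $H^8(K_4;\Z/2)$ has dimension~$3$ and $H_7(K_4)=\Z/2$, the $2$-group $H_8(K_4)$ has two generators. Since $\Sq^1(y\Sq^2y)=y^3\ne0$, the class $y\Sq^2y$ splits off a summand~$\Z/2$. Its kernel is therefore cyclic. It is generated by $[\C P^4]$, on which $x^4$ is non-zero. On~$Z$ the class $y$ is even because $8\mid n$, and $x^4=0$ mod~$2$. So the fundamental class of $Z$ is an even multiple of $[\C P^4]$. After subtracting a manifold over $\C P^\infty$ given by Lemma~\ref{L:torus}, we may assume that $[Z]$ has filtration at most~$7$.

The group $E^2_{7,1}$ has dimension~$2$. The differential $d_2$ leaving it is non-zero by~\eqref{E:sq}. The one entering it is non-zero because $\Sq^1\Sq^2(x^2y)=x^2y^2\ne0$ in the polynomial ring $H^*(K_4;\Z/2)$. So $[Z]$ has filtration at most~$6$, and $\wp^2[Z]=0$. Now map $[Z]$ to $\Omega_8(K(\Z/8,4))$ by~$\wp$. The group $H^6(K(\Z/8,4);\Z/2)$ is generated by $\Sq^2$ of the fundamental class, which pulls back to $\Sq^2(x^2)=0$. Since also $\Omega_3=0$, the image of $[Z]$ comes from $\Omega_8(S^4)$. There the product of $p$ with the generator of $H^4(S^4)$ is divisible by~$24$, by~\eqref{E:int}. Thus $\theta[Z]=0$.

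It remains to realise all pairs. The map $\C P^\infty\to Y_n$ with $z=x^2$ and Lemma~\ref{L:torus} give $(2,2),(0,24)\in\Lambda_n$. The manifold $\H P^2$ with $x=0$ gives $(n'^2,\pm n')\in\Lambda_n$, and hence $(0,2n')\in\Lambda_n$. For even $n$ we also have
\[ (0,n')=(n'^2,n')-\tfrac{n'^2}2\,(2,2)+\tfrac{n'}2\,(0,2n')\;. \]
So in all cases $\Lambda_n$ contains the pairs with $a$ even and $a\equiv b$ mod $\gcd(2n,24)$. If $8\mid n$, we are done. Otherwise these pairs form a subgroup of index~$2$ in the asserted lattice, and we need one more element. For odd $n$ we take $(n^2,n)$.

For even $n$ we use that $G_2/SO(4)$ is spin and carries a class $x\in H^2(G_2/SO(4);\Z/2)$ with $x^4\ne0$, see \cite[\S17]{BH}. It is bordant over $K_2$ to a manifold $Z$ for which $Z\to K_2$ is $4$-connected. Then $H^5(Z)\cong H_3(Z)=0$, so $Z$ lifts to~$Y_2$. This gives $(a,b)\in\Lambda_2$ with $a$ and $b$ odd. Put $k=n/2$. The inclusion $\Z/2\subset\Z/n$ is covered by a map $Y_2\to Y_n$ under which $z$ pulls back to~$k^2z$. Hence $(k^4a,k^2b)\in\Lambda_n$. If $n\equiv2$ mod~$4$, its first entry is odd. If $n\equiv4$ mod~$8$, its entries differ by $4$ mod~$8$. In both cases it is the required element.
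\end{proof}

\end{document}
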